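\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{pg}[subsection]{}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mls}{\mathscr}
\DeclareMathOperator{\Sp}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\Fit}{Fit}

\begin{document}

\title{A birational derived Torelli theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lieblich and Olsson showed that a K3 surface is determined by its derived category together with the codimension filtration, and asked for a birational version for arbitrary varieties. We prove such a version for all smooth projective complex varieties apart from one class of Calabi--Yau type. A filtered derived equivalence implies birationality unless the variety is generically fibered in varieties of dimension at least three, with torsion canonical bundle, on whose canonical covers the holomorphic forms of degrees one and two have a common kernel. The proof deforms the Fourier--Mukai kernel along a formal gerbe and uses no global Torelli theorem.
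\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\begin{pg}
Let $X$ and $Y$ be smooth projective complex varieties of dimension $n$, and let
$$
\Phi :D(Y)\rightarrow D(X)
$$
be a Fourier--Mukai equivalence with kernel $P\in D(X\times Y)$. It induces an isomorphism
$$
\Phi ^H:H^*(Y)\rightarrow H^*(X),\qquad v\mapsto p_{X*}\bigl(\ch (P)\cdot p_Y^*(v\cdot \mathrm{td}_Y)\bigr),
$$
which in general mixes the degrees. We call $\Phi $ \emph{filtered} if $\Phi ^H$ takes the class of a point into $H^{2n}(X)$ and the class of every curve into $H^{\geq 2n-2}(X)$. This holds whenever $\Phi ^H$ respects the filtration by degree. For K3 surfaces it is the condition studied in \cite{LO1, LO2}, where it is shown to force $X\simeq Y$.

The idea behind those papers is that a derived category with a filtration should do the work of a Hodge structure in a Torelli theorem. In \cite{LO3} Lieblich and Olsson ask whether conditions of this kind imply birationality in any dimension. We show that the answer is yes outside of one class of varieties.

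Call a smooth projective variety with trivial canonical bundle \emph{degenerate} if some nonzero tangent vector has zero contraction with every global $1$-form and every global $2$-form. Calabi--Yau varieties with $h^{1,0}=h^{2,0}=0$ are the basic examples. Abelian varieties, holomorphic symplectic varieties and their products are not degenerate. In particular a degenerate variety has dimension at least $3$. A \emph{degenerate fibration} on $X$ is a smooth proper morphism $X^\circ \rightarrow B$, defined on a dense open subset $X^\circ \subset X$, whose general fiber is connected and has torsion canonical bundle and degenerate canonical cover. The base may be a point.
\end{pg}

\begin{thm}\label{T:main}
Let $\Phi :D(Y)\rightarrow D(X)$ be a filtered equivalence. If $X$ has no degenerate fibration, then $X$ and $Y$ are birational.
\end{thm}

There is no assumption on the Kodaira dimension, and minimal models are not used. The hypothesis is easy to check in many cases.

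\begin{cor}\label{C:main}
Let $\Phi :D(Y)\rightarrow D(X)$ be a filtered equivalence. Then $X$ and $Y$ are birational in each of the following cases.
\begin{enumerate}
\item[(i)] The global $1$-forms and $2$-forms on $X$ have no common kernel at a general point.
\item[(ii)] One of $\omega _X$ and $\omega _X^{-1}$ has Iitaka dimension at least $n-2$.
\item[(iii)] $n=3$ and $\omega _X$ is not torsion.
\end{enumerate}
\end{cor}

Case (i) includes hyperk\"ahler varieties of any deformation type, Hilbert schemes of points on surfaces with $p_g>0$, and varieties of maximal Albanese dimension. It is closed under products and generically finite covers. We deduce Theorem \ref{T:main} by applying the following result to a generic fiber, so it matters that the field is arbitrary. The condition $(*)$, defined in \ref{P:star}, is a weak form of being filtered.

\begin{thm}\label{T:field}
Let $X$ and $Y$ be smooth projective geometrically connected varieties over a field $k$ of characteristic $0$, and let $\Phi :D(Y)\rightarrow D(X)$ be an equivalence satisfying $(*)$. Assume that $\omega _X$ is torsion and that the canonical cover of $X_{\bar k}$ is not degenerate. Then $X$ and $Y$ are birational over $k$.
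\end{thm}

\begin{pg}
Some cases were known. When $\omega _X$ or its inverse is big, every derived equivalence implies birationality, by Kawamata \cite{Ka}. For complex K3 surfaces the result follows from the classical Torelli theorem. Further cases, for a stronger notion of filtered equivalence, are treated in \cite{LO3}. For hyperk\"ahler varieties, and more generally symplectic ones, an arbitrary derived equivalence is known to give an isomorphism of rational Hodge structures \cite{Tae, Ab}. This does not suffice for birationality, already for K3 surfaces.

The difficulty is that $\Phi $ need not take any skyscraper sheaf to a skyscraper sheaf. On a K3 surface the square of the spherical twist by $\mls O_X$ acts trivially on cohomology, yet its kernel has full support. We remove the excess support by a deformation. Keep $X$ fixed and twist it by a sufficiently general formal gerbe over $k[[t]]$. Points and curves of $X$ deform as twisted sheaves, and through the filtration this forces $Y$ to deform to a \emph{projective} family, along with the kernel (Sections \ref{S:obs} and \ref{S:def}). On the other hand, a surface which supports a twisted sheaf on the generic fiber is isotropic for every $2$-form (Section \ref{S:supp}). This leaves room only for the graph of a birational map, which we then specialize (Section \ref{S:spec}). The fibration needed for Theorem \ref{T:main} is constructed in Section \ref{S:fib}.

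Several ideas are borrowed. Deforming a kernel to a generic fiber on which few sheaves survive is the method of Huybrechts, Macr\`\i\ and Stellari \cite{HMS}, who use nonalgebraic deformations of K3 surfaces. Deforming $Y$ as a moduli space of complexes on $X$ comes from \cite{LO1, LO2}. The behavior of kernels under first order gerby deformations, and the restriction of equivalences to fibers of the canonical map, were studied by Toda \cite{To2, To1}. Our obstruction calculation combines the $T^1$-lifting method of Ran and Kawamata with Pridham's idea of deriving semiregularity from Goodwillie's theorem \cite{Pr}.
\end{pg}

\begin{rem}
We do not answer the question for varieties with a degenerate fibration. For a Calabi--Yau threefold with $h^{2,0}=0$ there is no gerbe to deform along. Also, in contrast with \cite{LO2}, our arguments need characteristic $0$.
\end{rem}

\section{Filtered equivalences}\label{S:filt}

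\begin{pg}\label{P:star}
From now on $k$ is a field of characteristic $0$, and $X$ and $Y$ are smooth, projective and geometrically connected over $k$. We write $H^*$ for de Rham cohomology and $D(-)$ for the category of perfect complexes with its usual enhancement. An equivalence $\Phi :D(Y)\rightarrow D(X)$ \emph{satisfies $(*)$} if, for some ample invertible sheaf $L$ on $Y$,
$$
\Phi ^H(H^{2n}(Y))\subset H^{2n}(X)\quad \text{and}\quad \Phi ^H(c_1(L)^{n-1})\in H^{\geq 2n-2}(X). \eqno{(*)}
$$
\end{pg}

\begin{pg}\label{P:bochner}
Let $F$ be a smooth projective complex variety with torsion canonical bundle. By Yau's theorem and the Bochner principle \cite{Be}, its global forms are parallel for a Ricci-flat K\"ahler metric. The common kernel of the $1$-forms and $2$-forms is therefore a parallel subbundle $N_F\subset T_F$, and so a holomorphic direct summand. In particular degeneracy can be tested at any one point.
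\end{pg}

We will restrict equivalences to fibers by means of the following lemma. See \cite{LO4} for related results.

\begin{lem}\label{L:linear}
Let $A$ and $A'$ be smooth $k$-algebras, and let $\mls X\rightarrow \Sp A$ and $\mls Y\rightarrow \Sp A'$ be smooth projective morphisms with geometrically connected fibers. A $k$-linear equivalence of enhanced categories $D(\mls Y)\rightarrow D(\mls X)$ determines an isomorphism $A'\simeq A$ and is given by a kernel on $\mls X\times _A\mls Y$. In particular it induces equivalences on all fibers.
\end{lem}

\begin{proof}
The Hochschild cohomology of $\mls X$ over $k$ vanishes in negative degrees and equals $A$ in degree $0$, and likewise for $\mls Y$. This gives $A'\simeq A$. An $A$-linear structure on a $k$-linear stable category is the same as a map of $E_2$-algebras over $k$ from $A$ to its Hochschild cochains. Since $A$ is connective, such a map factors uniquely through the connective cover of the target, which here is the discrete ring $HH^0$. Thus the equivalence is $A$-linear. It is then given by a kernel on the fiber product \cite{BFN}, and it remains an equivalence after base change.
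\end{proof}

\section{The fibration attached to an equivalence}\label{S:fib}

In this section $k=\C $.

\begin{prop}\label{P:fib}
Let $\Phi :D(Y)\rightarrow D(X)$ be any equivalence. There are dense open subsets $X^\circ \subset X$ and $Y^\circ \subset Y$, a smooth affine variety $B$, and smooth projective morphisms
$$
X^\circ \rightarrow B\leftarrow Y^\circ
$$
whose fibers are connected with torsion canonical bundle, such that $\Phi $ restricts to a $B$-linear equivalence $D(Y^\circ )\rightarrow D(X^\circ )$.
\end{prop}

\begin{proof}
Let $Z\subset X\times Y$ be the support of the kernel, which is also the support of the inverse kernel. The two projections of $Z$ are surjective with connected fibers, and $\omega _X$ and $\omega _Y$ have the same degree on every complete curve mapping to $Z$ \cite[\S 6.1]{Hu}.

Regard $Z\rightarrow Y$ as a proper family of connected closed subsets $Z_y\subset X$. Call two points of $X$ equivalent if they are joined by a chain of such subsets. By the quotient theorem of Campana and Koll\'ar \cite[IV.4.16]{Ko}, there are a dense open subset $X^\circ $ and a proper morphism $X^\circ \rightarrow B$ whose fibers are connected and are full equivalence classes.

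Each $Z_y$ is either contained in $X^\circ $ or disjoint from it. The points $y$ of the first kind form an open subset $Y^\circ $, and we set
$$
Z^\circ :=Z\cap (X^\circ \times Y)=Z\cap (X\times Y^\circ ).
$$
The map $Z^\circ \rightarrow B$ is constant on each $Z_y$, so the image of $Z^\circ $ in $B\times Y^\circ $ maps properly and bijectively onto $Y^\circ $. As $Y^\circ $ is normal and the characteristic is $0$, this image is the graph of a morphism $Y^\circ \rightarrow B$. This morphism is proper with connected fibers, because $Z^\circ \rightarrow B$ is. Shrink $B$ so that it is smooth and affine and both morphisms are smooth.

The equivalence $\Phi $ matches the complexes supported on $Y\setminus Y^\circ $ with those supported on $X\setminus X^\circ $. It therefore induces an equivalence of the quotients $D(Y^\circ )\rightarrow D(X^\circ )$. By Lemma \ref{L:linear} this is $B$-linear, after composing $Y^\circ \rightarrow B$ with an automorphism of $B$ if necessary.

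Let $\Gamma $ be an integral curve in a fiber $X_b$, and fix $x_0\in X_b$. For each $j$ consider the projective scheme of chains $(x_0,y_1,x_1,\dots ,y_j,x_j)$ with $(x_{i-1},y_i)$ and $(x_i,y_i)$ in $Z$. Its image under $x_j$ is closed, and these images cover $X_b$. Since $\C $ is uncountable, one of them contains $\Gamma $. So there is a complete curve $T$ of chains for which $x_j:T\rightarrow X$ has image $\Gamma $. On $T$ we have
$$
\deg x_j^*\omega _X=\deg y_j^*\omega _Y=\deg x_{j-1}^*\omega _X=\dots =\deg x_0^*\omega _X=0.
$$
Thus $\omega _{X_b}=\omega _X|_{X_b}$ is numerically trivial, hence torsion \cite{Be}. The same holds for $Y_b$, which is derived equivalent to $X_b$.
\end{proof}

\begin{lem}\label{L:inherit}
If $\Phi $ is filtered and the fibers have positive dimension, then the induced equivalence between the generic fibers satisfies $(*)$.
\end{lem}

\begin{proof}
It suffices to check this on closed fibers. Let $d$ be their dimension, let $i:X_b\hookrightarrow X$ and $j:Y_b\hookrightarrow Y$ be the inclusions, and let $L$ be ample on $Y$. Let $v\in H^*(Y_b)$ be either the class of a point or $c_1(L)^{d-1}$. The class $v$ is invariant under monodromy. So is $w:=\Phi _b^H(v)$, since the kernel is defined over $B$. The normal bundles of the fibers are trivial, so $i_*w=\Phi ^H(j_*v)$. By assumption this lies in $H^{2n}(X)$, respectively $H^{\geq 2n-2}(X)$.

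It remains to note that $i_*$ is injective on invariant classes. Indeed, by Deligne \cite[4.1.1, 4.2.6]{De2} every invariant class is restricted from $X$, and the monodromy representation is semisimple, so that the Poincar\'e pairing is nondegenerate on the invariants.
\end{proof}

\section{Obstructions along a formal gerbe}\label{S:obs}

\begin{pg}\label{P:gerbe}
Let $R=k[[t]]$, $K=k((t))$ and $R_m=R/(t^{m+1})$, and let $X_m=X\times \Sp R_m$. Fix a finite affine cover of $X$ and \v Cech cocycles $\beta _1,\dots ,\beta _r$ representing a basis of $H^2(X,\mls O_X)$. Put
$$
\beta =\sum _{i=1}^rt^i\beta _i,\qquad \dot \beta =\sum _{i=1}^rit^{i-1}\beta _i,\qquad \alpha =\exp (\beta ).
$$
If $T$ is a scheme over some $R_m$, or a $t$-adic formal scheme, then $\alpha $ is a multiplicative $2$-cocycle on $X\times T$, and we can speak of $\alpha $-twisted sheaves and perfect complexes there. Modulo $t$ these are ordinary sheaves and complexes.

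A closed subset of dimension at most $1$ in a projective variety has a neighborhood $U$ which is a union of two affine open sets: remove the intersection of two suitable hypersurfaces. Since $H^2(U,\mls O_U)=0$, the twisting can be trivialized on $U$.
\end{pg}

\begin{pg}\label{P:obs}
We use the standard deformation theory of complexes \cite{Li, Lo1}. Let $T_{m+1}$ be affine and flat over $R_{m+1}$, and let $E$ be a twisted perfect complex on $X\times T_m$ with reduction $E_0$ modulo $t$. There is a class
$$
\ob (E)\in \Ext ^2(E_0,E_0)
$$
which vanishes if and only if $E$ lifts to $X\times T_{m+1}$. In that case the isomorphism classes of lifts form a torsor under $\Ext ^1(E_0,E_0)$. The same holds for any square-zero extension of the base, and for complexes on a smooth family. The obstruction is compatible with base change and with functors that are linear over the base.

For an $R_m$-complex $M$ we write $t^m:M\otimes ^{\mathbb L}k\rightarrow M$ for the map induced by $k\rightarrow R_m$, $1\mapsto t^m$.
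\end{pg}

\begin{lem}\label{L:derivative}
The following hold up to sign.
\begin{enumerate}
\item[(i)] If $E$ is a twisted perfect complex on $X_m$, then
$$
(m+1)t^m\ob (E)=\dot \beta \cdot \mathrm{id}_E\quad \text{in }\Ext ^2(E,E).
$$
\item[(ii)] Let $Y_{m+1}$ be smooth over $R_{m+1}$, with Kodaira--Spencer class $\kappa \in H^1(Y_m,T_{Y_m/R_m})$. If $G$ is a perfect complex on $Y_m$ with relative Atiyah class $\At (G)$, then
$$
(m+1)t^m\ob (G)=\kappa \circ \At (G)\quad \text{in }\Ext ^2(G,G).
$$
\end{enumerate}
\end{lem}

\begin{proof}
The map $R_{m+1}\rightarrow R_m[\epsilon ]/(\epsilon ^2)$, $t\mapsto t+\epsilon $, is a morphism of square-zero extensions of $R_m$, and it sends $t^{m+1}$ to $(m+1)t^m\epsilon $. So in each case the left side is the obstruction to lifting to the pulled back family. In (i) this family is the constant one with cocycle $\alpha \cdot (1+\epsilon \dot \beta )$. In (ii) it is the first order deformation of $Y_m$ with class $\kappa $. The right sides are the usual first order obstructions \cite{To2, Lo2}.
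\end{proof}

\begin{pg}\label{P:trace}
For an object $E$ of a dg category $\mls C$ there is a trace map
$$
\tau :\Ext ^i(E,E)\rightarrow HH_{-i}(\mls C).
$$
It is compatible with equivalences and base change, it is linear over Hochschild cohomology, and $\tau (\mathrm{id}_E)$ is the Chern character of $E$. For $\mls C=D(Y)$, the Hochschild--Kostant--Rosenberg isomorphism identifies $\tau $ on $\Ext ^2$ with the semiregularity map \cite{BF}. That is, up to nonzero rational factors the components of $\tau (u)$ are
$$
\mathrm{tr}(u\circ \At (E)^q)\in H^{q+2}(Y,\Omega ^q_Y).
$$
\end{pg}

\begin{prop}\label{P:semireg}
Let $E$ be a twisted perfect complex on $X_m$ with $\ch (E_0)\in H^{\geq 2n-2}(X)$. Then $\tau (\ob (E))=0$ in $HH_{-2}(X)$.
\end{prop}

\begin{proof}
Let $\mls C$ be the category of twisted perfect complexes on $X_m$. Hochschild, negative cyclic and periodic cyclic homology of twisted perfect complexes satisfy Zariski descent, by the compact generation theorem of \cite{Toen}. On affine open sets the twisting is trivial. Goodwillie's theorem \cite{Go}, that $HP(-/k)$ is invariant under nilpotent extensions, therefore gives
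\begin{equation}\label{E:good}
HP_*(\mls C/k)\simeq HP_*(X/k),\qquad HP_*(\mls C/k)\otimes _kR_m\simeq HP_*(\mls C/R_m).
\end{equation}
Let $N=\dim H^*(X)=\dim HH_*(X)$. The $R_m$-complex $HH(\mls C/R_m)$ reduces to $HH(X)$. Its homology thus has total length at most $(m+1)N$, with equality only if it is free. By \eqref{E:good}, the even and odd parts of $HP_*(\mls C/R_m)$ together have length exactly $(m+1)N$. Hence $HH_*(\mls C/R_m)$ is free, and the spectral sequence from it to $HP_*(\mls C/R_m)$ degenerates. In particular the map
$$
HC^-_0(\mls C/R_m)\rightarrow HP_0(\mls C/R_m)
$$
is injective.

By assumption $\ch (E_0)=\sum c_i\ch (F_{i,0})$, where the $c_i$ are rational numbers and the $F_{i,0}$ are structure sheaves of curves and points. The same equality holds in $HP_0(X/k)$, which is the even de Rham cohomology \cite{We}. By \ref{P:gerbe} each $F_{i,0}$ lifts to an object $F_i$ of $\mls C$. Moreover $\dot \beta \cdot \mathrm{id}_{F_i}=0$, since $\dot \beta $ vanishes in the cohomology of a neighborhood of the support.

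By \eqref{E:good} the equality $\ch (E)=\sum c_i\ch (F_i)$ holds in $HP_0(\mls C/k)$. It then holds in $HP_0(\mls C/R_m)$, in $HC^-_0(\mls C/R_m)$ by the injectivity above, and finally in $HH_0(\mls C/R_m)$. Lemma \ref{L:derivative} (i) now gives
$$
\pm (m+1)t^m\tau (\ob (E))=\dot \beta \cdot \ch (E)=\sum c_i\tau (\dot \beta \cdot \mathrm{id}_{F_i})=0.
$$
As $HH_*(\mls C/R_m)$ is free, $t^m:HH_{-2}(X)\rightarrow HH_{-2}(\mls C/R_m)$ is injective.
\end{proof}

\section{Deformations of the kernel}\label{S:def}

\begin{pg}\label{P:setup}
In this section $n\geq 2$, the canonical bundles of $X$ and $Y$ are trivial, and $\Phi :D(Y)\rightarrow D(X)$ is an equivalence with kernel $P$ satisfying $(*)$. Replacing $L$ by a power, we assume that $L$ is very ample and $H^1(Y,L)=0$. Let $C\subset Y$ be a curve cut out by $n-1$ sections of $L$. Choose a finite affine cover $\{U_i\}$ of $Y$ with $C\subset U_1\cup U_2$.

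For an affine open set $U\subset Y$, the equivalence $D(Y\times U)\rightarrow D(X\times U)$ induced by $\Phi $ takes the structure sheaf of the diagonal to $P|_{X\times U}$. Hence
\begin{equation}\label{E:ext}
\Ext ^q_{X\times U}(P,P)\simeq \Gamma (U,\textstyle \bigwedge ^qT_Y),
\end{equation}
compatibly with restriction to open subsets and to points. These groups vanish for $q<0$. For $q=1$ the isomorphism is inverse to the Kodaira--Spencer map of the family $P$.

A \emph{deformation of order $m$} consists of:
\begin{enumerate}
\item[(a)] a smooth lifting $Y_m$ of $Y$ over $R_m$, with a lifting $L_m$ of $L$;
\item[(b)] $\alpha $-twisted perfect complexes $P_{m,i}$ on $X\times U_{m,i}$ lifting $P$, where $U_{m,i}\subset Y_m$ is the open set corresponding to $U_i$;
\item[(c)] isomorphisms $\varphi _{ij}:P_{m,j}\rightarrow P_{m,i}$ over $X\times U_{m,ij}$ which reduce to the identity modulo $t$.
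\end{enumerate}
By \eqref{E:ext} and induction on $m$, every endomorphism of $P_{m,i}$ over an affine open subset of $U_{m,i}$ is multiplication by a function on that subset. So the composites
$$
c_{ijl}:=\varphi _{ij}\varphi _{jl}\varphi _{il}^{-1}
$$
form a $2$-cocycle $c$ with values in $1+t\mls O_{Y_m}$.
\end{pg}

\begin{prop}\label{P:lift}
Every deformation of order $m$ extends to order $m+1$.
\end{prop}

\begin{proof}
We lift in turn the complexes, the scheme and the polarization.

\emph{The complexes.} Choose smooth liftings $U_{m+1,i}$ of the $U_{m,i}$. By \eqref{E:ext} the obstruction to lifting $P_{m,i}$ is a bivector field on $U_i$. Smooth liftings of affine schemes are unique up to isomorphism, so these fields agree on overlaps. They define $\pi \in H^0(Y,\bigwedge ^2T_Y)$.

To show that $\pi =0$ we may extend $k$, and choose $y\in U_i(k)$ and a section of $U_{m+1,i}$ through $y$. Restricting $P_{m,i}$ to this section gives a twisted complex $E$ on $X_m$ with $E_0=\Phi (\mls O_y)$. Its obstruction is the image under $\Phi $ of
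$$
\pi (y)\in \textstyle \bigwedge ^2T_yY=\Ext ^2(\mls O_y,\mls O_y).
$$
By $(*)$ and Proposition \ref{P:semireg} we have $\tau (\ob (E))=0$, so $\tau (\pi (y))=0$ in $HH_{-2}(Y)$. The Atiyah class of $\mls O_y$ is, up to sign, the identity tensor in $T_yY\otimes T_y^*Y$, and the trace $\Ext ^n(\mls O_y,\mls O_y\otimes \omega _Y)\rightarrow H^n(Y,\omega _Y)$ is an isomorphism. It follows that the component of $\tau (\pi (y))$ in $H^n(Y,\Omega _Y^{n-2})=H^0(Y,\Omega _Y^2)^\vee $ is a nonzero multiple of $\sigma \mapsto \langle \pi ,\sigma \rangle (y)$. So the constant $\langle \pi ,\sigma \rangle $ is zero for every $2$-form $\sigma $.

Contracting with a volume form turns $\pi $ into a form $\theta \in H^0(Y,\Omega _Y^{n-2})$ with $\theta \wedge \sigma =0$ for all $\sigma $. To see that $\theta =0$ we may work over $\C $. There $\bar \theta \in H^{n-2}(Y,\mls O_Y)$ has zero product with $H^2(Y,\mls O_Y)$, so it vanishes by Serre duality. Thus $\pi =0$, and we can choose lifts $P_{m+1,i}$.

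\emph{The scheme.} Over $U_{ij}$ choose an identification of $U_{m+1,i}$ with $U_{m+1,j}$ extending the identity. Through $\varphi _{ij}$, the complexes $P_{m+1,i}$ and $P_{m+1,j}$ become two lifts of one complex. By \eqref{E:ext} their difference is a vector field. Changing the identification by a vector field changes the difference by the same vector field. So there is exactly one identification for which $\varphi _{ij}$ lifts. Use this one, and choose a lift of $\varphi _{ij}$.

On a triple overlap the identifications compose to an infinitesimal automorphism $g$ such that $c_{ijl}$ lifts to an isomorphism between $P_{m+1,i}$ and $g^*P_{m+1,i}$. As $c_{ijl}$ also lifts to a unit, these two complexes are isomorphic as lifts of $P_{m,i}$. Hence $g$ is the identity, and the $U_{m+1,i}$ glue to a smooth lifting $Y_{m+1}$.

\emph{The polarization.} Since $H^1(Y,L)=0$, the curve $C$ lifts to a flat curve $C_m\subset Y_m$ cut out by $n-1$ sections of $L_m$. Glue $P_{m+1,1}$ and $P_{m+1,2}$ along $\varphi _{12}$. The result is the kernel of an $R_{m+1}$-linear functor from complexes on $Y_{m+1}$ supported on $C$ to twisted complexes on $X_{m+1}$, and this functor reduces to $\Phi $. Thus $\Phi $ takes $\ob (\mls O_{C_m})$ to the obstruction of a twisted complex on $X_m$ lifting $\Phi (\mls O_C)$. By $(*)$ and Proposition \ref{P:semireg},
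$$
\tau (\ob (\mls O_{C_m}))=0.
$$

Let $h_m\in H^1(Y_m,\Omega ^1_{Y_m/R_m})$ be the class of $L_m$, so that $\ch _{n-1}(\mls O_{C_m})=h_m^{n-1}$. Apply Lemma \ref{L:derivative} (ii) to $\mls O_{C_m}$, compose with $\At ^{n-2}$ and take the trace. We get
$$
0=\kappa \lrcorner \, h_m^{n-1}=(n-1)(\kappa \lrcorner \, h_m)h_m^{n-2}\quad \text{in }H^n(Y_m,\Omega ^{n-2}_{Y_m/R_m}).
$$
The same lemma applied to $L_m$ gives $\kappa \lrcorner \, h_m=\pm (m+1)t^m\ob (L_m)$. The Hodge cohomology of $Y_m$ is free over $R_m$ \cite[5.5]{De1}. We conclude that $\ob (L_m)\cdot c_1(L)^{n-2}=0$ in $H^n(Y,\Omega _Y^{n-2})$. By the hard Lefschetz theorem $\ob (L_m)=0$, so $L_m$ lifts.
\end{proof}

\begin{pg}\label{P:limit}
Choose a compatible sequence of deformations of all orders. By Grothendieck's existence theorem the $Y_m$ are the reductions of a smooth projective $R$-scheme $Y_R$. Write $\widehat Y$ for its $t$-adic completion.

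A compatible system of perfect complexes over the truncations of a $t$-adically complete noetherian ring comes from a perfect complex over that ring \cite[Tag 0CQG]{St}. So the derived limits $\widehat P_i$ of the $P_{m,i}$ are twisted perfect complexes on the formal schemes $X\times \widehat U_i$, and the $\varphi _{ij}$ pass to the limit. The direct sums of their cohomology sheaves glue to a coherent sheaf $\mls H$ on $X\times \widehat Y$, twisted by the product of $\alpha $ and $c$.

The Fitting ideals of a twisted sheaf are ordinary ideal sheaves. By the existence theorem again, $\Fit _0(\mls H)$ defines a closed subscheme
$$
W\subset X\times Y_R.
$$
On each affine formal chart, $W$ is the locus where $\widehat P_i$ is not acyclic. This description commutes with pullback.
\end{pg}

\begin{lem}\label{L:onto}
The projection $W_K\rightarrow X_K$ is surjective.
\end{lem}

\begin{proof}
A closed point of $X_K$ extends to a point $x\in X(V)$, where $V$ is a discrete valuation ring finite over $R$. Let $\varpi $ be a uniformizer and $k'$ the residue field. Let $\mls G^q$ be the cohomology sheaves of the restriction of the kernel to $x\times \widehat Y_V$. There are exact sequences of ordinary sheaves on $Y_{k'}$
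$$
0\rightarrow \mls G^q/\varpi \rightarrow \mls H^q(P|_{\bar x\times Y})\rightarrow \mls G^{q+1}[\varpi ]\rightarrow 0.
$$
If the point is not in the image of $W_K$, then each $\mls G^q$ is killed by a power of $\varpi $. Then $\mls G^q/\varpi $ and $\mls G^q[\varpi ]$ have the same class in $K_0(Y_{k'})$, so $P|_{\bar x\times Y}$ has class zero. This is impossible, because it is the image of $\mls O_{\bar x}$ under an equivalence.
\end{proof}

\section{Supports of twisted sheaves}\label{S:supp}

The next result is the reason for introducing the gerbe.

\begin{prop}\label{P:isotropic}
Let $V$ be a discrete valuation ring finite over $R$, with fraction field $F$. Let $S$ be an integral flat projective $V$-scheme of relative dimension $2$, and let $f:S\rightarrow X$ be a $k$-morphism. Suppose that the completion $\widehat S$ carries an $f^*\alpha $-twisted coherent sheaf $\mls F$ with $\Fit _0(\mls F)=0$. Then for every $\sigma \in H^0(X,\Omega _X^2)$ the relative form $f^*\sigma $ vanishes on the smooth locus of $S_F$.
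\end{prop}

\begin{proof}
The Fitting ideals of $\mls F$ come from ideals on $S$. Let $\rho >0$ be minimal with $\Fit _\rho (\mls F)\neq 0$, and blow up this ideal. Then $\Fit _{\rho -1}=0$ and $\Fit _\rho $ is invertible, so the quotient of $\mls F$ by its $\Fit _\rho $-torsion is locally free of rank $\rho $ \cite[Tag 0F7M]{St}. After a further blowing up we may assume that $S_F$ is smooth. The determinant of this quotient is an invertible sheaf twisted by $f^*\alpha ^\rho $. So on a finer cover of $\widehat S$ there is a $1$-cochain of units $g$ with
\begin{equation}\label{E:cob}
\exp (\rho f^*\beta )=\delta g.
\end{equation}

Write $V=k'[[s]]$. Let $\Omega ^1_S$ be the sheaf of universally finite differentials of $S$ over $k$. It is coherent, and its completion is the sheaf of continuous differentials on $\widehat S$. On $S_F$ it is an extension of $\Omega ^1_{S_F/F}$ by $\mls O_{S_F}\,ds$. Applying $d\log $ to \eqref{E:cob} shows that $f^*d\beta $ is zero in
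$$
H^2(\widehat S,\widehat \Omega ^1_S)=H^2(S,\Omega ^1_S).
$$
We have $d\beta =\sum t^id\beta _i+\dot \beta \,dt$, and $d\beta _i=0$ in $H^2(X,\Omega ^1_X)$ because the Hodge spectral sequence degenerates. Hence $f^*\dot \beta \,dt=0$. Multiply by $f^*\sigma $ and restrict to $S_F$, where $\Omega ^3_S=\Omega ^2_{S_F/F}\otimes ds$. Since $dt/ds\neq 0$, we obtain
\begin{equation}\label{E:periods}
\sum _{i=1}^rit^{i-1}\int _{S_F}f^*(\beta _i\cdot \sigma )=0.
\end{equation}

The cycle $f_*[S_{\bar F}]$ on $X_{\bar F}$ is algebraically equivalent to a cycle defined over $\bar k$. So the integrals in \eqref{E:periods} lie in $\bar k$, and as $t$ is transcendental each of them vanishes. Thus $\int _{S_F}f^*(\gamma \cdot \sigma )=0$ for all $\gamma \in H^2(X,\mls O_X)$. This statement is insensitive to the ground field, so we may descend $X$, $S_F$, $f$ and $\sigma $ to a finitely generated field and embed that field in $\C $. Taking $\gamma =\bar \sigma $ gives $\int f^*\sigma \wedge \overline {f^*\sigma }=0$, whence $f^*\sigma =0$.
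\end{proof}

\begin{cor}\label{C:finite}
In the setting of \ref{P:setup} and \ref{P:limit}, assume that the $2$-forms on $X$ have no common kernel. Then $W_K$ has an irreducible component which is dominant and generically finite over both $X_K$ and $Y_K$.
\end{cor}

\begin{proof}
By Lemma \ref{L:onto} some component $\Gamma $ dominates $X_K$, so $\dim \Gamma \geq n$. It suffices to show that $\Gamma $ is generically finite over its image in $Y_K$. Suppose not, and take a general point $w\in \Gamma (\bar K)$. Then $\Gamma $ is smooth at $w$, both over $X_K$ and over $p_Y(\Gamma )$, and there is a nonzero $v\in T_w\Gamma $ with $dp_Y(v)=0$. Necessarily $dp_X(v)\neq 0$. Since $dp_X$ is surjective, the hypothesis gives a $2$-form $\sigma $ on $X$ and a vector $u\in T_w\Gamma $ with
$$
(p_X^*\sigma )(v,u)\neq 0.
$$

Choose a subvariety of $p_Y(\Gamma )_{\bar K}$ of dimension at most $1$ which is smooth at $p_Y(w)$ and whose tangent space contains $dp_Y(u)$. Its preimage in $\Gamma _{\bar K}$ is smooth at $w$ and tangent to $u$ and $v$. Cutting down, we find an integral surface in $\Gamma _{\bar K}$, smooth at $w$ and tangent to $u$ and $v$, whose image in $Y_{\bar K}$ has dimension at most $1$. It is defined over the fraction field of some $V$ finite over $R$. Let $S$ be its closure in $X\times Y_V$.

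The image $T\subset Y_V$ of $S$ has special fiber of dimension at most $1$, so $H^2(\widehat T,t\mls O_{\widehat T})=0$. Taking logarithms, we see that $c$ becomes a coboundary on $\widehat T$, and therefore on $\widehat S$. So the pullback of $\mls H$ to $\widehat S$ can be regarded as an $\alpha $-twisted sheaf. Its zeroth Fitting ideal vanishes, because $S$ is integral and contained in $W_V$. By Proposition \ref{P:isotropic} the form $p_X^*\sigma $ vanishes on the surface at $w$, a contradiction.
\end{proof}

\section{The birational map and its specialization}\label{S:spec}

\begin{pg}\label{P:points}
We keep the setting of \ref{P:setup} and \ref{P:limit}. Let $V$ be any complete discrete valuation ring dominating $R$, with uniformizer $\varpi $ and fraction field $F$. A point $y\in Y_R(V)=Y_K(F)$ gives, by pulling back one of the $\widehat P_i$, a twisted perfect complex $E_y$ on $X\times \Spf V$. Write $W_y\subset X_F$ for the fiber of $W_K$ over $y$.

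For two such points, $\RHom (E_y,E_{y'})$ is a perfect complex of $V$-modules. As $\Phi $ is fully faithful, its reduction modulo $\varpi $ is $\RHom (\mls O_{\bar y},\mls O_{\bar y'})$. It follows that
\begin{equation}\label{E:homs}
\Ext ^{<0}(E_y,E_{y'})=0,\qquad \Hom (E_y,E_{y'})/\varpi \hookrightarrow \Hom (\mls O_{\bar y},\mls O_{\bar y'}),
\end{equation}
and that $\Hom (E_y,E_{y'})$ is free. In particular $\Hom (E_y,E_y)=V$.
\end{pg}

The following is a form of the usual characterization of point objects (compare \cite[\S 4.1]{Hu}).

\begin{lem}\label{L:point}
Let $z\in X(F)$ be an isolated point of $W_y$.
\begin{enumerate}
\item[(i)] The set $W_y$ consists of $z$ alone.
\item[(ii)] If $z$ is also an isolated point of $W_{y'}$, then $y=y'$.
\end{enumerate}
\end{lem}

\begin{proof}
Extend $z$ to a section over $V$. The section lies in an affine chart $\Spf A$ on which the twisting is trivial, so we may view its structure sheaf $\mls O_z$ as a twisted sheaf. Let $\mathfrak m$ be the maximal ideal of $A[1/\varpi ]$ given by $z$. The cohomology of $(E_y)_{\mathfrak m}$ is nonzero and of finite length. Let $a\leq b$ be the lowest and highest degrees in which it occurs.

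Morphisms to and from $\mls O_z$ can be computed over $A$, and on them inverting $\varpi $ is the same as localizing at $\mathfrak m$. Hence
\begin{align*}
\Hom (E_y,\mls O_z[-b])\otimes F&=\Hom (H^b(E_y)_{\mathfrak m},F)\neq 0,\\
\Hom (\mls O_z[-a],E_y)\otimes F&=\Hom (F,H^a(E_y)_{\mathfrak m})\neq 0.
\end{align*}
Choose a nontorsion morphism of each kind. The composite
$$
E_y\rightarrow \mls O_z[-b]\rightarrow E_y[a-b]
$$
is nonzero on $H^b$ at $\mathfrak m$. By \eqref{E:homs} we get $a=b$, and the composite is a nonzero element of $V$. So a nonzero scalar multiple of the identity of $E_y$ factors through $\mls O_z[-b]$. This proves (i). It also shows that both morphisms become isomorphisms at $\mathfrak m$.

For (ii), let $b'$ be the corresponding integer for $y'$. Composing through $\mls O_z$ gives nonzero maps $E_y\rightarrow E_{y'}[b'-b]$ and $E_{y'}\rightarrow E_y[b-b']$. So $b=b'$. By \eqref{E:homs}, a generator of $\Hom (E_y,E_{y'})$ has nonzero reduction. Thus $\bar y=\bar y'$, and the generator is an isomorphism.

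Suppose $y\neq y'$, and let $e\geq 1$ be maximal with $y\equiv y'$ modulo $\varpi ^e$. Modulo $\varpi ^{e+1}$ the two points differ by a nonzero tangent vector. By \eqref{E:ext}, the complexes $E_y$ and $E_{y'}$ modulo $\varpi ^{e+1}$ are then nonisomorphic as lifts of their common reduction modulo $\varpi ^e$. But the automorphisms of that reduction are scalars, so our isomorphism can be rescaled to an isomorphism of lifts. This is a contradiction.
\end{proof}

\begin{pg}\label{P:KT}
We recall the specialization theorem of Kontsevich and Tschinkel \cite{KT}. Consider two smooth proper schemes with geometrically connected fibers over $k[[t]]$, where $k$ has characteristic $0$. If their generic fibers are birational over $k((t))$, then their special fibers are birational over $k$. For fibers which are not ruled, the only case we need, this goes back to Matsusaka and Mumford \cite{MM}.
\end{pg}

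\begin{prop}\label{P:core}
Theorem \ref{T:field} holds if $n\geq 2$, the bundle $\omega _X$ is trivial, and the $2$-forms on $X$ have no common kernel.
\end{prop}

\begin{proof}
Equivalences commute with Serre functors, so $\omega _Y$ is trivial too, and we are in the setting of \ref{P:setup}. Let $\Gamma \subset W_K$ be the component given by Corollary \ref{C:finite}, with its reduced structure, and let $d$ be its degree over $X_K$. Extend the valuation of $K$ to a discrete valuation on a Galois closure of $K(\Gamma )/K(X)$. Let $F$ be the completion and $V$ its ring of integers.

The $d$ embeddings of $K(\Gamma )$ in $F$ over $K(X)$ give distinct points
$$
(z,y_1),\dots ,(z,y_d)\in \Gamma (F).
$$
They lie over the generic point of $\Gamma $, where $W_K\rightarrow Y_K$ is quasi-finite. So $z$ is isolated in each $W_{y_j}$. By Lemma \ref{L:point} (ii) we have $d=1$. By Lemma \ref{L:point} (i) the finite \'etale $F$-scheme $\Gamma \times _{Y_K,y_1}\Sp F$ is a single rational point, so $\Gamma $ also has degree $1$ over $Y_K$. Thus $X_K$ and $Y_K$ are birational, and by \ref{P:KT} so are $X$ and $Y$.
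\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

\begin{pg}\label{P:trivial}
We first prove Theorem \ref{T:field} when $\omega _X$ is trivial. We may assume $n>0$. If $X$ has no nonzero $1$-form, then Proposition \ref{P:core} applies. Otherwise choose an elliptic curve $E$ over $k$ which is not a geometric isogeny factor of the Albanese variety of $X$ or of $Y$, and let $\eta $ be a nonzero $1$-form on $E$.

The $2$-forms on $X\times E$ have no common kernel. Indeed, suppose that $(v,e)$ is in the kernel. Its contraction with $\lambda \wedge \eta $, for $\lambda $ a $1$-form on $X$, is $\lambda (v)\eta -\eta (e)\lambda $. Nonzero forms on $X$ vanish nowhere, so $e=0$ and all $\lambda (v)=0$. The $2$-forms of $X$ also kill $v$, so $v=0$ since $X$ is not degenerate.

The equivalence $D(Y\times E)\rightarrow D(X\times E)$ induced by $\Phi $ satisfies $(*)$. This is because the $n$-th power of a product polarization is a linear combination of $c_1(L)^{n-1}\times [\mathrm{pt}]$ and $[\mathrm{pt}]\times [E]$. So Proposition \ref{P:core} gives a birational map $X\times E\dashrightarrow Y\times E$. By the choice of $E$, every rational map from $X$ or $Y$ to $E$ is constant, also after extending the field. The birational map therefore lies over an automorphism of the curve $E$, which we may take to be the identity. Thus $X$ and $Y$ become birational over $k(E)$. Applying \ref{P:KT} at the origin of $E$ shows that they are birational over $k$.
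\end{pg}

\begin{pg}
Next suppose that $\omega _X$ has finite order $e$. Then so does $\omega _Y$. Put
$$
X^\times =\Sp _X\bigoplus _{j\in \Z }\omega _X^j.
$$
Its ring of global functions is $k[s^{\pm 1}]$, where $s$ trivializes $\omega _X^e$. The map $X^\times \rightarrow \Sp k[s^{\pm 1}]$ is smooth and projective, and its geometric fibers are the canonical cover of $X$. Define $Y^\times $ in the same way.

A quasi-coherent complex on $X^\times $ is a quasi-coherent complex $G$ on $X$ with an isomorphism $G\otimes \omega _X\simeq G$. The kernel of an equivalence satisfies $P\otimes p_X^*\omega _X\simeq P\otimes p_Y^*\omega _Y$. So $\Phi $ lifts to an equivalence between quasi-coherent complexes on $Y^\times $ and on $X^\times $. The lift commutes with pushforward to $Y$ and $X$, hence with pullback, and it preserves compact objects. By Lemma \ref{L:linear} it induces an equivalence between the generic fibers over $k(s)$.

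This equivalence satisfies $(*)$ for the pullback of $L$, as one sees by applying it to the pullbacks of a closed point and of a complete intersection curve. By \ref{P:trivial} the generic fibers are birational over $k(s)$. So $X^\times $ and $Y^\times $ are birational over $k$, and we obtain a birational map
$$
X\times \mathbb P^1\dashrightarrow Y\times \mathbb P^1.
$$
Neither $X$ nor $Y$ is uniruled. The map and its inverse therefore preserve the rulings, and they descend to birational maps between $X$ and $Y$. This proves Theorem \ref{T:field}. \qed
\end{pg}

\begin{pg}
Now let $\Phi $ be as in Theorem \ref{T:main}, and consider the fibrations $X^\circ \rightarrow B\leftarrow Y^\circ $ of Proposition \ref{P:fib}. If the fibers are points we are done. Otherwise the generic fiber of $X^\circ \rightarrow B$ has torsion canonical bundle. Its canonical cover is not degenerate, since $X$ has no degenerate fibration and the formation of global forms commutes with base change. By Lemma \ref{L:inherit} the equivalence between the generic fibers satisfies $(*)$. Theorem \ref{T:field}, applied with $k=\C (B)$, shows that the generic fibers are birational over $\C (B)$. Hence $X$ and $Y$ are birational. \qed
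\end{pg}

\begin{proof}[Proof of Corollary \ref{C:main}]
Suppose that $X^\circ \rightarrow B$ is a degenerate fibration with general fiber $F$, so that $\dim F\geq 3$. In case (iii) this forces $F=X$, which is excluded. Every rational map defined by a power of $\omega _X$ or $\omega _X^{-1}$ is constant on $F$. So both Iitaka dimensions are at most $n-3$, which excludes case (ii).

For case (i), the direct summand $N_F\subset T_F$ of \ref{P:bochner} is nonzero, and the $1$-forms of $X$ vanish on it. Let $\sigma $ be a $2$-form on $X$. Contraction with $\sigma $ maps $N_F$ into the conormal bundle of $F$, which is trivial. The components $N_F\rightarrow \mls O_F$ of this map extend to $1$-forms on $F$, because $N_F$ is a direct summand. They are therefore zero, by the definition of $N_F$. So $N_F$ lies in the common kernel of the $1$-forms and $2$-forms of $X$, contrary to (i).

In each case $X$ has no degenerate fibration, and Theorem \ref{T:main} applies.
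\end{proof}

\end{document}
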